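\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath,enumerate,hyperref}
\usepackage[top=30truemm,bottom=30truemm,left=25truemm,right=25truemm]{geometry}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\Pkt}{\mathrm{Pkt}}
\newcommand{\Orb}{\mathrm{Orb}}
\newcommand{\SOrb}{\mathrm{SOrb}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sN}{\mathsf{N}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
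\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{A formula for the Galois periods on symplectic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $E/F$ be a quadratic extension of number fields, split at infinity. Consider a cusp form on $\Sp_{2n}(\A_E)$, generic or not, whose transfer to $\GL_{2n+1}$ is cuspidal. Under a mild local hypothesis we prove an Euler product formula for the square of its period over $\Sp_{2n}(F)\backslash\Sp_{2n}(\A_F)$. The formula involves a quotient of two adjoint $L$-values, and it reduces global distinction to base change and local conditions.
\end{abstract}
\maketitle
\subsection*{Key words} Galois periods, distinction problems, relative trace formula, twisted endoscopy
\subsection*{MSC(2020)} 11F67$\cdot$11F70$\cdot$11F72$\cdot$22E55
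\tableofcontents

\section{Introduction}
Let $E=F[\delta]$ be a quadratic extension of number fields, with $\delta^2=d\in F$. Write $\A$ for the adeles of $F$, a bar for the conjugation of $E/F$, and $\eta$ for the associated quadratic character. Put $H=\Sp_{2n}$, $G=\Res_{E/F}H$ and $N=2n+1$. The Galois period of a cusp form $\varphi$ on $G(\A)=\Sp_{2n}(\A_E)$ is
\[\cP(\varphi)=\int_{[H]}\varphi(h)\,dh,\qquad [H]=H(F)\backslash H(\A).\]
A cuspidal representation is called distinguished if $\cP$ is not identically zero on it. Periods of this kind were introduced by Harder, Langlands and Rapoport \cite{HLR}. Prasad \cite{Pra} conjectured that their local analogues are governed by the extensions of the Langlands parameter from $E$ to $F$, and Lu \cite{Lu} used the theta correspondence to study this question for $\Sp_{2n}$. The philosophy of Sakellaridis and Venkatesh \cite{SV} suggests that $|\cP(\varphi)|^2$ should be an Euler product. This paper is about that global statement.

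Let $\Pi$ be a self-dual cuspidal representation of $\GL_N(\A_E)$ with trivial central character. Arthur attaches to it a finite packet $\Pkt(\Pi_v)$ of representations of $G(F_v)$ for each place $v$ of $F$. The global packet $\Pkt(\Pi)$ consists of all restricted tensor products of members of these local packets, and each of them is cuspidal with multiplicity one. If $\Pi$ is Galois invariant, then it is the base change of a unique cuspidal representation $\Pi_0$ of $\GL_N(\A)$ with trivial central character \cite{AC}. By uniqueness, $\Pi_0$ is self-dual. Set
\[\cL^\Sigma=\frac{L^\Sigma(1,\Pi_0,\wedge^2\otimes\eta)}{L^\Sigma(1,\Pi_0,\wedge^2)},\]
where $\Sigma$ is a finite set of places, and let $\cL_v$ be the corresponding local factor. Here $\wedge^2$ is the adjoint representation of the dual group $\SO_N(\C)$, and $\cL^\Sigma$ is finite and nonzero. We fix a finite set $\Sigma_0$ of bad places, depending only on $n$ and $E/F$ (see \S\ref{sec:GL}).

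\begin{thm}\label{thm:main}
Assume that every archimedean place of $F$ splits in $E$. If $\Pi$ is not Galois invariant, then no member of $\Pkt(\Pi)$ is distinguished. Suppose that $\Pi$ is Galois invariant and that one of the following holds:
\begin{enumerate}[(a)]
\item $\Pi$ is square-integrable at a finite place of $E$ which is split over $F$;
\item at two odd inert places, $\Pi$ is unramified and tempered with $N$ distinct Satake eigenvalues.
\end{enumerate}
Then for each place $v$ and each $\pi_v\in\Pkt(\Pi_v)$ there is a linear form $\ell_{\pi_v}\in\Hom_{H(F_v)}(\pi_v,\C)$, depending only on $\pi_v$ and $\Pi_{0,v}$, with the following property. For every $\pi\in\Pkt(\Pi)$ and every nonzero $\varphi=\otimes\varphi_v\in\pi$ which is spherical outside $\Sigma\supset\Sigma_0$,
\begin{equation}\label{eq:main}
\frac{|\cP(\varphi)|^2}{\|\varphi\|^2}=C\cdot\frac{L^\Sigma(1,\Pi_0,\wedge^2\otimes\eta)}{L^\Sigma(1,\Pi_0,\wedge^2)}\cdot\prod_{v\in\Sigma}\frac{|\ell_{\pi_v}(\varphi_v)|^2}{\|\varphi_v\|^2}.
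\end{equation}
The constant $C>0$ is independent of $\Pi$, $\pi$, $\varphi$ and $\Sigma$. Moreover:
\begin{enumerate}[(i)]
\item if $v$ splits, then $\ell_{\pi_v}$ is the canonical pairing when $\pi_v=\tau\boxtimes\tau^\vee$, and is zero otherwise;
\item if $v\notin\Sigma_0$ and $\varphi_v$ is a spherical unit vector, then $|\ell_{\pi_v}(\varphi_v)|^2=\cL_v$;
\item for every $v$, at least one $\ell_{\pi_v}$ is nonzero. At a non-split place these forms are characterized, up to scalars of modulus one, by the local character identity \eqref{eq:local}.
\end{enumerate}
In particular $\Pkt(\Pi)$ has distinguished members, and $\pi$ is distinguished if and only if $\ell_{\pi_v}\neq0$ for all $v$.
\end{thm}

No genericity is assumed. Hypothesis (b) does not force any ramification, so forms of level one are allowed. It holds almost always for cohomological representations.

\begin{coro}\label{cor:coh}
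Let $F$ be totally real, and let $\Pi_0$ be a regular algebraic self-dual cuspidal representation of $\GL_N(\A)$ with trivial central character. For all but finitely many totally real quadratic extensions $E/F$, the base change $\Pi$ satisfies \textup{(b)}, so that \eqref{eq:main} holds. In that case $\Pkt(\Pi)$ has a distinguished member which, at each real place of $F$, is the tensor product of a holomorphic discrete series and its contragredient.
\end{coro}

For $n\geq2$ such a member has no Whittaker model.

Galois periods are well understood for $\GL_n(\A_E)$, with respect to $\GL_n$ by Flicker \cite{Fli} and with respect to unitary groups by Jacquet \cite{Jac} and Feigon--Lapid--Offen \cite{FLO}. The groups $\SL_2$ and $\SL_n$ are treated in \cite{AP,AM}. For $\Sp_{2n}$ with $n$ arbitrary, the published results known to us are local; see \cite{BP,BW,Lu}. The closest global work is that of Getz and Wambach \cite{GW}. They proved a nonvanishing theorem for Galois periods on unitary groups, under local hypotheses, by comparison with a twisted relative trace formula on $\GL_n$. Our comparison is the analogue of theirs for the twisted endoscopy between $\Sp_{2n}$ and $\GL_{2n+1}$.

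Let $H'=\PGL_N$ and $G'=\Res_{E/F}H'$, and let $U\subset G'$ be a projective unitary group. The proof has three parts:
\begin{itemize}
\item we match the double cosets in $H\backslash G/H$ and in $U\backslash G'/H'$, and compare their stable orbital integrals;
\item we construct test functions which make both relative trace formulas elliptic and stable;
\item we isolate $\Pi$, and use the known formulas for the two periods on $\GL_N$.
\end{itemize}
The first part is the following theorem. Matching is defined in \S\ref{sec:orbits}.

\begin{thm}\label{thm:transfer}
Let $v$ be a finite place of $F$.
\begin{enumerate}[(i)]
\item Every $f\in C_c^\infty(G(F_v))$ matches some $f'\in C_c^\infty(G'(F_v))$, and conversely.
\item For all but finitely many $v$, the characteristic functions of $G(\cO_v)$ and $G'(\cO_v)$ match.
\end{enumerate}
\end{thm}

For the second part, under (a), we use the stabilizing functions familiar from the work of Kottwitz and Labesse \cite{Lab}. Under (b) we use a feature of Galois pairs that has no analogue for the usual trace formula. At an inert place, the double cosets far out in the chamber are \emph{elliptic}, so they detect unramified principal series.

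\begin{rem}
We do not treat packets with non-cuspidal transfer, and we do not compute $C$. At the ramified non-split places we do not express the condition $\ell_{\pi_v}\neq0$ in terms of component groups. We use Arthur's classification \cite{Art} and so inherit its prerequisites; see \cite{AGIKMS,HD} for recent work on them.
\end{rem}

Here is the plan. Section \ref{sec:orbits} describes the double cosets, and \S\ref{sec:transfer} proves Theorem \ref{thm:transfer}. Section \ref{sec:GL} deals with the relative characters of $G'$, and \S\ref{sec:aux} with the test functions at the auxiliary places. Theorem \ref{thm:main} and Corollary \ref{cor:coh} are proved in \S\ref{sec:proof}. The appendix states the results quoted from the literature, under the labels (A1)--(A3), (N1)--(N2), (P1)--(P2) and (M).

\section{The double cosets}\label{sec:orbits}
In this section $F$ denotes either our number field or one of its completions, so the algebra $E=F[\delta]$ may be split. Let $H=\Sp(W)$ and $V=F^N$.

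\subsection{Two symmetric spaces}
Let $S=\{y\in G:y\bar y=1\}$. Let $S'$ be the variety of nondegenerate Hermitian matrices of size $N$ modulo scalars, on which $G'$ acts by $x\cdot g={}^t\bar gxg$. Let $U$ be the stabilizer of the identity matrix. The maps $g\mapsto\bar g^{-1}g$ and $g\mapsto{}^t\bar gg$ give bijections
\[H(F)\backslash G(F)\cong S(F),\qquad U(F)\backslash G'(F)\cong S'(F).\]
For $S$, this holds because $H^1(F,H)$ is trivial. For $S'$, it holds because our Hermitian spaces are classified by the discriminant and $N$ is odd. The group $H$ acts on $S$ by conjugation, and $H'$ acts on $S'$ by $x\mapsto{}^thxh$.

An element $y\in S$ has eigenvalues $\lambda_1^{\pm1},\dots,\lambda_n^{\pm1}$. For $x\in S'$, the matrix $y_x=\bar x^{-1}x$ has determinant one and is conjugate to its inverse $\bar y_x$. So its eigenvalues are $1,\lambda_1^{\pm1},\dots,\lambda_n^{\pm1}$. In both cases we call
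\[P(z)=\prod_{i=1}^n\Big(z-\frac{\lambda_i+\lambda_i^{-1}}2\Big)\]
the invariant of the point. It has coefficients in $F$, because $a=(y+\bar y)/2$ and $a=(y_x+\bar y_x)/2$ are $F$-rational, with characteristic polynomials $P^2$ and $(z-1)P^2$. The operator $a$ is self-adjoint for the symplectic form in the first case. In the second case, write $x=A+\delta B$ with $A$ symmetric and $B$ alternating. Then $y_x$ preserves $A$ and $B$, so $a$ is self-adjoint for both.

Call $P$ regular if it is separable and $P(\pm1)\neq0$. For regular $P$ put
\[L_0=F[a]/(P),\quad L=L_0[b]/(db^2-a^2+1),\quad T_P=\ker(\Nm_{L/L_0}),\quad\fD_P=L_0^\times/\Nm L^\times.\]
Call $P$ elliptic if it is regular and the torus $T_P$ is anisotropic.

\begin{lem}\label{lem:orbits}
Let $P$ be regular. The $H(F)$-orbits in $S(F)$ with invariant $P$ are parametrized by $\fD_P$, and their stabilizers are isomorphic to $T_P$. The same holds for the $H'(F)$-orbits in $S'(F)$.
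\end{lem}
\begin{proof}
Let $\iota$ be the involution of $L/L_0$. A point of $S(F)$ is an element $y=a+\delta b$ with $a$ self-adjoint, $b$ skew-adjoint, $ab=ba$ and $a^2-db^2=1$. If its invariant is $P$, then $W$ is free of rank one over $L$. The symplectic form becomes $\mathrm{tr}_{L/F}(\gamma bw\iota(w'))$ with $\gamma\in L_0^\times$ well defined modulo norms. Every $\gamma$ occurs, since all symplectic spaces of dimension $2n$ are isomorphic.

For $x=A+\delta B$, we have $A=\bar x(1+y_x)/2$, so $A$ is nondegenerate. The skew-adjoint operator $X=A^{-1}B$ satisfies $y_x=(1+\delta X)/(1-\delta X)$. Hence $V=F\oplus L$, with $X$ acting by $0$ and by $b/(1+a)$. After scaling $x$, the form $A$ is $\langle1\rangle\oplus\mathrm{tr}_{L/F}(\gamma w\iota(w'))$. Again $\gamma\in\fD_P$ is arbitrary and classifies the orbit. The stabilizers are read off from these models.
\end{proof}

\subsection{Orbital integrals}
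Let $F$ be local. For a test function $f$ on $G(F)$, put $\Phi_f(\bar g^{-1}g)=\int_{H(F)}f(hg)\,dh$ and
\[\Orb(y,f)=\int_{T_P(F)\backslash H(F)}\Phi_f(h^{-1}yh)\,dh,\qquad\SOrb(P,f)=\sum_y\Orb(y,f).\]
The sum runs over the orbits with regular invariant $P$. For $f'$ on $G'(F)$, define $\Phi_{f'}$ on $S'(F)$ by integrating over $U(F)$. Define its orbital integrals in the same way, with the same measure on $T_P(F)$. We say that $f$ and $f'$ \emph{match} if $\SOrb(P,f)=\SOrb(P,f')$ for all regular $P$.

For $F$ nonarchimedean, we call $f$ (or $f'$) \emph{special} if it is supported on points with elliptic invariant and its orbital integrals depend only on the invariant. On the regular set one can prescribe orbital integrals to be any locally constant compactly supported function of the orbit. So every special $f$ matches a special $f'$, and conversely.

Suppose that $E=F\times F$. Then $S(F)=\Sp_{2n}(F)$, and $S'(F)$ is the twisted space of bilinear forms modulo scalars. Our correspondence of invariants is the norm correspondence between $\GL_N$ and $\Sp_{2n}$. So matching is the usual twisted endoscopic matching of $\Phi_f$ and $\Phi_{f'}$; see (A3).

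\section{The transfer and the fundamental lemma}\label{sec:transfer}
Let $F$ be a $p$-adic field. We reduce Theorem \ref{thm:transfer} to the nonstandard endoscopy between $\mathfrak{so}_{2k+1}$ and $\mathfrak{sp}_{2k}$.

\subsection{Descent}
Let $P_0$ be a monic polynomial of degree $n$ which has $-1$ as a root of multiplicity $m$, and put $k=n-m$. On a small compact open neighborhood $\Omega$ of $P_0$ there is an analytic factorization $P=P_+P_-$ into coprime factors, with $\deg P_-=m$, $P_+(-1)\neq0$ and $P_-(1)\neq0$. Put
\[M=\Sp_{2k}\times\Sp_{2m},\qquad M_q=\SO(q)\times\Sp_{2m},\]
where $q$ runs over the similarity classes of quadratic forms of dimension $2k+1$.

Let $Y=(Y_+,Y_-)$ lie in the Lie algebra of one of these groups. To each eigenvalue $\mu$ of $Y_\pm$ attach the number $\lambda=\pm(1+\delta\mu)/(1-\delta\mu)$, omitting one zero eigenvalue in the orthogonal case. These numbers define two polynomials $P_\pm$. Let $\omega\subset\mathfrak m(F)$ and $\omega_q\subset\mathfrak m_q(F)$ be the sets of $Y$ for which $(P_+,P_-)$ is the factorization of an element of $\Omega$. They are the inverse images of the same compact open set of characteristic polynomials.

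\begin{lem}\label{lem:descent}
The inverse images of $\Omega$ in $S(F)$ and in $S'(F)$ are respectively
\[\omega\times^{M(F)}H(F)\qquad\text{and}\qquad\bigsqcup_q\omega_q\times^{M_q(F)}H'(F),\]
compatibly with the invariants.
\end{lem}
\begin{proof}
The factorization of $P$ and the self-adjoint operator $a$ give orthogonal decompositions $W=W_+\oplus W_-$ and $V=V_+\oplus V_-$. Here $W_-$ and $V_-$ are the kernels of $P_-(a)^2$, and have dimension $2m$.

On $W_\pm$ we can write $y=\pm(1+\delta Y_\pm)/(1-\delta Y_\pm)$ for a unique $Y_\pm\in\mathfrak{sp}(W_\pm)$. The group $H(F)$ is transitive on such decompositions of $W$, with stabilizer $M(F)$. This proves the first assertion.

The form $A$ is nondegenerate on $V_+$. The form $B=\bar x(y_x-1)/2\delta$ is nondegenerate on $V_-$. Put $Y_+=A^{-1}B$ on $V_+$ and $Y_-=d^{-1}B^{-1}A$ on $V_-$. Then $Y_+\in\mathfrak{so}(V_+,A)$, $Y_-\in\mathfrak{sp}(V_-,B)$, and $y_x=\pm(1+\delta Y_\pm)/(1-\delta Y_\pm)$ on $V_\pm$. So $x$ is equivalent to the datum of $Y$ and of $(V_+,A;V_-,B)$, the two forms being taken up to a common scalar. The $H'(F)$-orbits of the latter data are classified by the similarity class $q$ of $A|_{V_+}$. Since $\dim V_+$ is odd, the similitude group of $q$ is $\mathbb G_m\times\SO(q)$. Hence the stabilizer in $H'$ is $M_q$.
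\end{proof}

\subsection{Proof of Theorem \ref{thm:transfer}}
(i) Multiply $f$ and $f'$ by characteristic functions of compact open sets of invariants. This reduces us to functions supported over some $\Omega$ as above. By Lemma \ref{lem:descent}, the functions $\SOrb(\cdot,f)$ then obtained are exactly the stable orbital integrals of the functions in $C_c^\infty(\omega)$. The functions $\SOrb(\cdot,f')$ are exactly the sums over $q$ of stable orbital integrals of functions in $C_c^\infty(\omega_q)$. These two spaces coincide, by (N1) applied to the first factors of $M$ and $M_q$.

(ii) Let $p$ be odd and $d$ a unit, and give volume one to the groups of $\cO$-points. By Lang's theorem, $\Phi_f$ and $\Phi_{f'}$ are the characteristic functions of $S(\cO)$ and $S'(\cO)$. Both stable orbital integrals vanish unless $P$ is integral. If it is, take for $\Omega$ its residue class, and for $m$ the multiplicity of $-1$ as a root of its reduction. By Hensel's lemma, $P_+$ and $P_-$ generate the unit ideal, and $P_+(-1)$ and $P_-(1)$ are units.

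The proof of Lemma \ref{lem:descent} now works over $\cO$. For an integral point, the standard lattices split along $W_\pm$ or $V_\pm$, and the forms used on the summands are unimodular. The operators $Y_\pm$ are integral. Conversely, if $Y_\pm$ is integral with invariant in $\Omega$, then $1-\delta Y_\pm$ is invertible over $\cO_E$, because its eigenvalues $2/(1\pm\lambda)$ are units. A unimodular form of odd rank is unique up to similarity, and is split. So the parts of $S(\cO)$ and $S'(\cO)$ above $\Omega$ are
\[(\omega\cap\mathfrak m(\cO))\times^{M(\cO)}H(\cO)\qquad\text{and}\qquad(\omega_q\cap\mathfrak m_q(\cO))\times^{M_q(\cO)}H'(\cO),\]
with $q$ split. Thus $\SOrb(P,f)$ and $\SOrb(P,f')$ are the stable orbital integrals of the characteristic functions of $\mathfrak m(\cO)$ and $\mathfrak m_q(\cO)$ at corresponding points. They are equal for large $p$, by (N2). \qed

\section{The relative characters of $G'$}\label{sec:GL}
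We return to the number field $F$, and fix a nontrivial character of $\A/F$. Let $\Sigma_0$ be a finite set of places which contains the archimedean places, those where $2d$ is not a unit or the character is ramified, and the exceptions to Theorem \ref{thm:transfer}(ii). Fix local Haar measures on $H,G,H',G',U$ which give volume one to the integral points outside $\Sigma_0$, and use the product measures on the adelic groups.

For a unitary representation $\pi$ and linear forms $\ell,\ell'$ on it, put
\[J_{\ell,\ell'}(f)=\sum_e\ell(\pi(f)e)\overline{\ell'(e)},\]
where $e$ runs over an orthonormal basis. For $\pi\in\Pkt(\Pi)$ we write $J_\pi=J_{\cP,\cP}$.

Assume that $\Pi$ is the base change of $\Pi_0$, and view it as a representation of $G'(\A)$. Let $I_\Pi$ be its relative character for the periods over $[U]$ and $[H']$. Let $I_v=J_{\alpha_v,\beta_v}$ be the local relative character formed with the inner product $\vartheta_v$, in the notation of (P1). It is nonzero and depends only on $\Pi_{0,v}$.

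\begin{lem}\label{lem:GL}
Let $\Pi$ be unramified outside $\Sigma\supset\Sigma_0$, and let $f'=\otimes f'_v$ be the unit outside $\Sigma$.
\begin{enumerate}[(i)]
\item There is a constant $C_0\neq0$, independent of $\Pi$ and $\Sigma$, with
$I_\Pi(f')=C_0\,\cL^\Sigma\prod_{v\in\Sigma}I_v(f'_v)$. For $v\notin\Sigma$, the value of $I_v$ on the unit is $\cL_v$.
\item Let $v=w\bar w$ be split, and let $f_v$ match $f'_v$. Then
\[I_v(f'_v)=\epsilon_vc_v\sum_{\tau\in\Pkt(\Pi_w)}\Theta_\tau(\Phi_{f_v}),\]
where $|\epsilon_v|=1$, the number $c_v>0$ is independent of $\Pi$, and $c_v=1$ for $v\notin\Sigma_0$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) We have
\begin{align*}
L(s,\Pi\times\Pi)&=L(s,\Pi_0\times\Pi_0)\,L(s,\Pi_0\times\Pi_0\otimes\eta),\\
L(s,\Pi,\mathrm{As})&=L(s,\Pi_0,\mathrm{Sym}^2)\,L(s,\Pi_0,\wedge^2\otimes\eta).
\end{align*}
So the quotient $L(s,\Pi_0\times\Pi_0\otimes\eta)L(s,\Pi,\mathrm{As})/L(s,\Pi\times\Pi)$ equals $L(s,\Pi_0,\wedge^2\otimes\eta)/L(s,\Pi_0,\wedge^2)$. The assertion now follows from (P1). All the local factors here are positive for real $s\geq1$, so $\cL_v$ and $\cL^\Sigma$ are positive.

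(ii) Here $\Pi_w\cong\Pi_{\bar w}$ is self-dual. By (P1), $\beta_v$ is the mirabolic pairing of the two factors, and $\alpha_v$ is the same pairing composed with the Chevalley involution on one factor. After a left translation, the Chevalley involution is an involution of the Whittaker model of $\Pi_w$. It multiplies the invariant inner product by a positive scalar, so it is an isometry. The translations only introduce positive constants independent of $\Pi$. Hence $I_v(f'_v)$ is such a constant times the twisted trace of $\Phi_{f'_v}$ on $\Pi_w$, formed with a unitary intertwining operator. This operator differs from the Whittaker-normalized one by a scalar of modulus one. Now apply (A3). For $v\notin\Sigma_0$, evaluate on the units with $\Pi_w$ unramified. Since $\cL_v=1$, this gives $c_v=1$.
\end{proof}

\section{The special functions at an auxiliary place}\label{sec:aux}
Call $v$ \emph{auxiliary} if it lies below a place as in hypothesis (a), or is one of the two places in hypothesis (b). By (A1), the packet $\Pkt(\Pi_v)$ then has a single member $\pi_v$.

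\begin{prop}\label{prop:aux}
Let $v$ be auxiliary.
\begin{enumerate}[(i)]
\item There is a special function $f'$ on $G'(F_v)$ with $I_v(f')\neq0$.
\item There are finitely many linear forms $c_\theta$ on $\Hom_{H(F_v)}(\pi_v,\C)$, with trivial common kernel, and special functions $f_\theta$ on $G(F_v)$ such that
$J_{\ell,\ell'}(f_\theta)=c_\theta(\ell)\overline{c_\theta(\ell')}$ for all $\ell,\ell'$.
\end{enumerate}
\end{prop}

In case (a) we have $\pi_v=\tau\boxtimes\tau^\vee$ with $\tau$ square-integrable. The space of invariant forms is a line, and the relative characters are multiples of $\Theta_\tau(\Phi_f)$. The character $\Theta_\tau$ is stable, since $\tau$ forms a packet. It is not identically zero on the elliptic regular set, by the orthogonality relations. So it is nonzero on some special function. This proves (ii), and (i) follows from Lemma \ref{lem:GL}(ii).

In the rest of this section we treat case (b), and drop $v$ from the notation. Thus $E/F$ is an unramified extension of $p$-adic fields and $p$ is odd.

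\subsection{Coordinates}
Choose a basis $e_1,\dots,e_n,\bar e_n,\dots,\bar e_1$ of $W\otimes E$ in which the symplectic form pairs $e_i$ only with $\bar e_i$. The Hermitian form $h(w,w')=\delta\langle\bar w,w'\rangle$ is diagonal in this basis. The map $y\mapsto hy$ identifies $S(F)$ with a set of Hermitian matrices, on which $G(F)$ acts by $x\cdot g={}^t\bar gxg$. Choose a similar basis $e_1,\dots,e_n,e_0,\bar e_n,\dots,\bar e_1$ of $V\otimes E$, with $e_0\in V$. In the rest of this section, matrices and their conjugates refer to these bases.

The following notation applies to both $G$ and $G'$. Let $\sB=\sT\sN$ and $\sB^-=\sT\sN^-$ be the upper and lower triangular Borel subgroups. Let $\Delta$ be the square root of the modulus character of $\sB(F)$. We identify the diagonal points of $S(F)$ or $S'(F)$ with $\sT(F)$, using the base point $h$ or $1$. Then $a\in\sT(E)$ acts on them by multiplication by $\Nm(a)$.

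Let $R$ be the stabilizer of a diagonal point $x$, or the group $H'(F)$. It is defined by an involution which preserves $\sT$ and exchanges $\sB$ and $\sB^-$. Let $K$ be the Moy--Prasad subgroup of depth one for the norm in which the $i$-th basis vector has length $|x_{ii}|^{1/2}$; for $H'(F)$ take $x=1$. It is a pro-$p$ group stable under the involution. Its Iwahori factorization gives
\begin{equation}\label{eq:K}
K=(K\cap R)(K\cap\sB)=(K\cap R)(K\cap\sB^-);
\end{equation}
see \cite{KT}. Write $e_K$ for the idempotent of $K$.

\subsection{Constant terms}
Let $\rho$ be $\pi_v$ or $\Pi_v$. It is an irreducible principal series, and its exponents $\chi$ form a regular Weyl orbit of unitary unramified characters. The normalized Jacquet modules for $\sN$ and $\sN^-$ are direct sums of these characters. Choose eigenvectors $e_\chi$ and $e'_\chi$ in them which are dual under Casselman's Hermitian pairing \cite{Cas}.

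An $R$-invariant form $\ell$ on $\rho$ has constant terms $\ell^+$ and $\ell^-$ \cite{KT,Lag}. These are the linear forms on the two Jacquet modules defined by the smooth form $\ell\circ\rho(e_K)$. By \eqref{eq:K}, they give the asymptotics of $\ell(\rho(a)e)$ for $a\in\sT(E)$ far out in the chamber that contracts $\sN$, respectively $\sN^-$.

Realize $\rho$ as the representation induced from $(\sB^-,\chi)$. The sections supported on the big cell map onto the line $\C e_\chi$, and $\rho(a)$ shrinks their supports to the base point. Hence $\ell^+(e_\chi)$ is the coefficient of $\ell$ on the open $R$-orbit through the base point. The same holds for $\ell^-(e'_\chi)$, with $\sB$ in place of $\sB^-$.

Because $S(F)$ is a single orbit, an $H(F)$-invariant form $\ell$ is the same as a family $(\ell_x)_{x\in S(F)}$ with $\ell_{x\cdot g}=\ell_x\circ\rho(g)$. The same applies to $U(F)$-invariant forms and $S'(F)$. For $x\in\sT(F)$, equivariance under $\sT(E)$ gives expansions
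\begin{equation}\label{eq:exp}
\ell_x^+(e_\chi)=\Delta(x)\sum_{\theta\circ\Nm=\chi}c(\ell,\theta)\theta(x),\qquad
\ell_x^-(e'_\chi)=\Delta(x)^{-1}\sum_{\theta\circ\Nm=\chi}c'(\ell,\theta)\theta(x),
\end{equation}
where $\theta$ runs over characters of $\sT(F)$.

\begin{lem}\label{lem:const}
\begin{enumerate}[(i)]
\item For each exponent $\chi$, the forms $c(\cdot,\theta)$ with $\theta\circ\Nm=\chi$ have trivial common kernel.
\item For $G$, the form $c'(\cdot,\theta)$ is a nonzero multiple of $c(\cdot,\theta)$.
\item For $G'$, we have $\beta^-(e'_\chi)\neq0$ if and only if $\chi_{N+1-i}=\chi_i^{-1}$ for all $i$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Every $\sB^-(E)$-orbit of Hermitian matrices in our space contains a monomial matrix. Its image $s$ in the Weyl group is an involution, and the orbit is open exactly when $s=1$. The stabilizer of this matrix contains the elements $z\,s(\bar z)^{-1}$ with $z\in\sT(E)$. Since $\chi$ is unitary and modulus characters are positive, the orbit can carry an invariant form only if $s\chi=\chi$. By regularity, $s=1$. So $\ell$ is determined by its restriction to the open orbits, which proves (i).

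(iii) The form $\beta^-$ is invariant under $\sT(E)\cap H'(F)$, so the condition is necessary. Suppose that it holds. The same Mackey argument, with regularity, shows that only the open $H'(F)$-orbit can carry an invariant form. This orbit is unique, by Hilbert's Theorem 90. Since $\beta\neq0$, we get $\beta^-(e'_\chi)\neq0$.

(ii) The longest Weyl element exchanges $\sN$ and $\sN^-$. It acts on diagonal points by inversion followed by a fixed translation. Hence $c'(\cdot,\theta)$ is a nonzero multiple of $c(\cdot,\theta^{-1})$.

For a simple root $\gamma$, put $s_\gamma\bullet\theta=(s_\gamma\theta)(\eta\circ\gamma)$. This is the Weyl action shifted by $\eta$ composed with the half sum of the positive roots. So the longest element sends $\theta$ to $\theta^{-1}$. It is therefore enough to show that $c(\cdot,s_\gamma\bullet\theta)$ is a nonzero multiple of $c(\cdot,\theta)$.

By transitivity of constant terms, we may replace $G$ by the Levi subgroup attached to $\gamma$. We then replace $\rho$ by a summand of its Jacquet module, which is an irreducible principal series with two exponents $\chi$ and $s_\gamma\chi$. Up to factors $\GL_1$, the Levi subgroup is $\GL_2$ acting on binary Hermitian matrices, or $\SL_2$ acting on those of a fixed determinant.

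For $\GL_2$ and each $\theta=(\theta_1,\theta_2)$ above $\chi$, (P2) gives a nonzero family whose only coefficient above $\chi$ is at $\theta$. Its only coefficient above $s_\gamma\chi$ is at $(\theta_2\eta,\theta_1\eta)=s_\gamma\bullet\theta$. Restriction gives such families for $\SL_2$ as well. By the argument for (i), both coefficients are nonzero and these families span the space of all families. This proves (ii).
\end{proof}

\subsection{Proof of Proposition \ref{prop:aux} in case (b)}
Let $t\in\sT(F)$ be far out in the chamber that contracts $\sN$. Let $u$ run over $2^n$ diagonal matrices whose first $n$ entries represent $(F^\times/\Nm E^\times)^n$. The remaining entries are chosen so that
\[u=\diag(u_1,\dots,u_n,u_n^{-1},\dots,u_1^{-1})\ \text{ for }G,\qquad u=\diag(u_1,\dots,u_n,1,u_n,\dots,u_1)\ \text{ for }G'.\]
Let $(R_1,K_1)$ be the groups attached to the point $ut$. Let $(R_2,K_2)$ be those attached to $u$ in the case of $G$, and to $H'(F)$ in the case of $G'$. Conjugating $R_1$ and $R_2$ to the standard subgroups turns $e_{K_1}*e_{K_2}$ into a test function for our double cosets. Let $f_t$, respectively $f'_t$, be the sum of these functions over $u$.

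We claim that $f_t$ and $f'_t$ are special. The group $K_1\cap\sN$ is much larger than $K_2\cap\sN$, and $K_1\cap\sN^-$ is much smaller than $K_2\cap\sN^-$. Successive approximation with \eqref{eq:K} therefore gives
\[K_1K_2=(K_1\cap R_1)(K_1\cap\sT)(K_2\cap R_2).\]
So the $u$-th summand meets only the double cosets of the elements of $K_1\cap\sT$. Its orbital integral is constant on them, because two such elements lie in the same double coset only if they differ by $\sT\cap R_1$ and $\sT\cap R_2$.

The invariants $P$ of these double cosets do not depend on $u$. Their $\lambda_i$ lie in $F^\times$; they are close to $t_i$ for $G$ and to $t_i/t_{N+1-i}$ for $G'$. Hence $L=E^n$, so $P$ is \emph{elliptic} and $\fD_P=(F^\times/\Nm E^\times)^n$. An element conjugating the point for $u$ to the point for $u'$ centralizes the regular diagonal matrix with eigenvalues $\lambda_i^{\pm1}$. So it is diagonal, and $u'/u$ is a norm. Thus the $2^n$ summands account for the $2^n$ orbits above $P$. Each has total mass one, and the Jacobian in the Weyl integration formula depends only on $P$. So their orbital integrals are equal, and the claim follows.

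If $\ell_i$ is invariant under $R_i$, then $J_{\ell_1,\ell_2}(e_{K_1}*e_{K_2})$ is a matrix coefficient of $\rho$, evaluated far out in the chamber. Casselman's asymptotic formula gives
\begin{equation}\label{eq:cas}
J_{\ell_1,\ell_2}(e_{K_1}*e_{K_2})=\sum_\chi\ell_1^+(e_\chi)\overline{\ell_2^-(e'_\chi)}.
\end{equation}

For $G$, insert \eqref{eq:exp} into \eqref{eq:cas} and sum over $u$. Only the terms with the same $\theta$ on both sides survive. Using Lemma \ref{lem:const}(ii), we obtain
\[J_{\ell,\ell'}(f_t)=\Delta(t)\sum_\theta\kappa_\theta\,c(\ell,\theta)\overline{c(\ell',\theta)}\,\theta(t),\qquad\kappa_\theta\neq0.\]
The characters $\theta$ are linearly independent on any translate of the chamber. So suitable linear combinations $f_\theta$ of the $f_t$ satisfy (ii), with $c_\theta=c(\cdot,\theta)$.

For $G'$, Lemma \ref{lem:const}(iii) shows that the exponents occurring in \eqref{eq:cas} are exactly those with $\chi_{N+1-i}=\chi_i^{-1}$. Let $\chi_0$ be the ordering of the inducing characters of $\Pi_{0,v}$ with $\chi_0\circ\Nm=\chi$. Since $\Pi_{0,v}$ is self-dual and $\chi$ is regular, $\chi_{0,N+1-i}=\chi_{0,i}^{-1}$. By (P2) and Lemma \ref{lem:const}(i), the family $\alpha$ has exactly one nonzero coefficient above $\chi$. It is at $\theta_\chi=(\chi_{0,i}\eta^{i+j})_i$, where $j\in\{0,1\}$ makes $\theta_\chi$ trivial on scalars. As $N+1$ is even, $\theta_\chi(u)=1$. Also $\Delta(u)=1$. Hence
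\[I_v(f'_t)=\Delta(t)\sum_\chi\kappa'_\chi\,\theta_\chi(t),\qquad\kappa'_\chi\neq0.\]
This is a nonempty sum of distinct characters, so it is nonzero for some $t$. This proves (i). \qed

\section{The comparison of the trace formulas}\label{sec:proof}
From now on all archimedean places of $F$ split in $E$. We allow test functions which are Schwartz at infinity, and for those we treat the archimedean places as a single place. Let $K_f$ and $K_{f'}$ be the automorphic kernels, and put
\[J(f)=\int_{[H]\times[H]}K_f,\qquad I(f')=\int_{[U]\times[H']}K_{f'}.\]

\subsection{The geometric side}
\begin{lem}\label{lem:geom}
Suppose that $f$ and $f'$ match at all places and are both special at a finite place $v_1$. Then both integrals converge absolutely and $J(f)=I(f')$.
\end{lem}
\begin{proof}
Unfolding the first variable gives
\[J(f)=\int_{[H]}\sum_{y\in S(F)}\Phi_f(h^{-1}yh)\,dh.\]
Only points with elliptic invariant contribute. To prove convergence, embed $S$ as a closed subvariety of a representation of $H$, and let $A_0$ be a maximal split torus of $H$. No nontrivial cocharacter of $A_0$ has a limit on a contributing point $y$. Indeed, the limit would have the same invariant and an isotropic stabilizer, contrary to Lemma \ref{lem:orbits}. So there is $\varepsilon>0$ such that every $a\in A_0(\R)^\circ$ dilates some nonzero weight coordinate of $y$ by at least $\|a\|^\varepsilon$. The contributing points lie in a fixed lattice, and a Siegel set is contained in $A_0(\R)^\circ$ times a compact set. Hence the sum, with $|f|$ in place of $f$, is rapidly decreasing on a Siegel set.

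We obtain $J(f)=\sum_P\mathrm{vol}([T_P])\sum_y\Orb(y,f)$, where $y$ runs over the rational orbits above $P$. Let $r$ be the number of fields in $L_0$. By class field theory,
\[1\longrightarrow\fD_P\longrightarrow\bigoplus_v\fD_P(F_v)\longrightarrow(\Z/2)^r\longrightarrow1\]
is exact. If $P$ contributes, then it is elliptic at $v_1$, so $\fD_P(F_{v_1})$ maps onto $(\Z/2)^r$. The adelic orbital integral is invariant under $\fD_P(F_{v_1})$, because $f_{v_1}$ is special. So the sum over the rational orbits is $2^{-r}$ times the sum over the adelic orbits:
\[J(f)=\sum_P2^{-r}\,\mathrm{vol}([T_P])\prod_v\SOrb(P,f_v).\]
By Lemma \ref{lem:orbits}, the same argument gives the same expression for $I(f')$, with $f'_v$ in place of $f_v$.
\end{proof}

\subsection{The spectral side}
Assume that $\Pi$ is the base change of $\Pi_0$. Let $\Sigma\supset\Sigma_0$ be a finite set outside which $\Pi$ is unramified. We consider pure tensors $f$ and $f'$ which are compactly supported and equal to the units outside $\Sigma$.

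\begin{prop}\label{prop:spec}
Suppose that $f_v$ matches $f'_v$ for all $v\in\Sigma$, and that both are special at one finite place. Then
\begin{equation}\label{eq:spec}
\sum_{\pi\in\Pkt(\Pi)}J_\pi(f)=C_0\,\cL^\Sigma\prod_{v\in\Sigma}I_v(f'_v).
\end{equation}
\end{prop}
\begin{proof}
Choose levels $K$ and $K'$ for $f$ and $f'$, hyperspecial outside $\Sigma$. A cuspidal datum of $G$ has the form $\tau_1\otimes\dots\otimes\tau_k\otimes\sigma$, with $\sigma$ on a smaller symplectic group. Its transfer is the cuspidal datum of $G'$ made of the $\tau_i$, their duals, and the cuspidal support of the transfer of $\sigma$. By (A2), we may shrink $K'$ at the places in $\Sigma$ so that the transfer of every datum of level $K$ has level $K'$.

Let $\mu'$ be the multiplier which (M) attaches to $\Pi$ and $K'$. It involves only the archimedean places and the split places outside $\Sigma$. Pull it back to $G$ along the transfer of infinitesimal characters and Satake parameters. The Weyl group of $\Sp_{2n}$ embeds in that of $\GL_N$, compatibly with the embedding of Cartan subalgebras. So the invariance and growth conditions in (M) are preserved, and the pull-back $\mu$ is a multiplier for $G$.

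The function $\mu'$ vanishes on every cuspidal datum of level $K'$ other than $\Pi$, and on all twists of these data. So $\mu$ vanishes on every cuspidal datum of $G$ of level $K$ other than the members of $\Pkt(\Pi)$. On those members it equals $1$. By Langlands' decomposition along cuspidal data, the kernels of $\mu\star f$ and $\mu'\star f'$ are cuspidal, and
\[J(\mu\star f)=\sum_{\pi\in\Pkt(\Pi)}J_\pi(f),\qquad I(\mu'\star f')=I_\Pi(f').\]
The sum is finite, by (A1).

It remains to see that the multipliers preserve matching. They act only at split places, where matching is equivalent to the character identities in (A3). Let $\Pi'$ be a tempered self-dual representation of $\GL_N$ at such a place. Its twisted character, as a function of $f'$, is a relative character of $\Pi'\boxtimes\Pi'$. For $\tau\in\Pkt(\Pi')$, the distribution $\Theta_\tau(\Phi_f)$ is a relative character of $\tau\boxtimes\tau^\vee$. So a multiplier for $G'$ and its pull-back multiply the two sides of the identity by the same scalar. Thus $\mu\star f$ and $\mu'\star f'$ are finite sums of matching pairs, with unchanged special components. Now apply Lemma \ref{lem:geom} and Lemma \ref{lem:GL}(i).
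\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Suppose first that some $\pi\in\Pkt(\Pi)$ is distinguished. At a split place $v=w\bar w$ we get $\pi_{\bar w}\cong\pi_w^\vee$. Hence $\Pi_{\bar w}\cong\Pi_w$ for almost all such $v$. At an inert place, an unramified representation is Galois invariant. By strong multiplicity one, $\Pi$ is Galois invariant.

Now assume that $\Pi$ is Galois invariant and that (a) or (b) holds. Enlarge $\Sigma$ so that it contains the auxiliary places, and put $Z=C_0\cL^\Sigma$. By Theorem \ref{thm:transfer} and (A3), the test function at any place can be chosen freely on either side. At infinity we take functions on $G$ which are finite under a maximal compact subgroup.

\emph{Step 1: the local identity.} We claim that for every $v$ there are unique distributions $S_{\pi_v}$, not all zero, such that
\begin{equation}\label{eq:S}
I_v(f'_v)=\sum_{\pi_v\in\Pkt(\Pi_v)}S_{\pi_v}(f_v)
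\end{equation}
for matching $f_v$ and $f'_v$. Here $S_{\pi_v}$ is the relative character of a sesquilinear form on $\pi_v$ which is $H(F_v)$-invariant in each variable.

For split $v$ this is Lemma \ref{lem:GL}(ii). For non-split $v$ there is an auxiliary place $v_1\neq v$, and we may assume that $v\in\Sigma$. At each $v'\neq v$ in $\Sigma$, fix a matching pair with $I_{v'}(f'_{v'})\neq0$. By Proposition \ref{prop:aux}(i), the pair at $v_1$ can be taken special. Then \eqref{eq:spec} has the form \eqref{eq:S}. Uniqueness follows from the linear independence of inequivalent irreducible representations. In particular $S_{\pi_v}$ depends only on $\pi_v$ and $\Pi_{0,v}$.

Let $v_1$ be any auxiliary place. Its packet is a singleton, and we can separate the members of the packets at the other places. So \eqref{eq:spec} and \eqref{eq:S} give, for each $\pi\in\Pkt(\Pi)$ unramified outside $\Sigma$,
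\begin{equation}\label{eq:fact}
J_\pi(f)=Z\prod_{v\in\Sigma}S_{\pi_v}(f_v),
\end{equation}
provided that $f_{v_1}$ is special.

\emph{Step 2: the identity \eqref{eq:fact} holds for all $f$.} Put $S^1=\prod_{v\neq v_1}S_{\pi_v}$. Regard $\cP$, on the vectors which are spherical outside $\Sigma$, as an element of
\[\Hom_{H(F_{v_1})}(\pi_{v_1},\C)\otimes\Big(\bigotimes_{v\in\Sigma,\,v\neq v_1}\pi_v\Big)^*.\]
The first factor is finite-dimensional, by Proposition \ref{prop:aux}(ii). Put $\xi_\theta=(c_\theta\otimes1)(\cP)$. Taking $f_{v_1}=f_\theta$ in \eqref{eq:fact} gives
\[J_{\xi_\theta,\xi_\theta}=Z\,S_{\pi_{v_1}}(f_\theta)\,S^1.\]
If $S^1=0$, then all $\xi_\theta$ vanish. So $\cP=0$, and \eqref{eq:fact} holds for all $f$.

Otherwise the nonzero $\xi_\theta$ are proportional to one another. Since the $c_\theta$ have trivial common kernel, $\cP$ is a pure tensor. Thus $J_\pi=D\otimes S^1$, where $D$ is a relative character of $\pi_{v_1}$. We must show that $D=ZS_{\pi_{v_1}}$.

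In case (a), the relative characters of $\pi_{v_1}$ form a line. The two sides agree on a special function on which $S_{\pi_{v_1}}$ is nonzero, so they are equal. In case (b), let $v_2$ be the other auxiliary place. By Proposition \ref{prop:aux}(i), we can choose the $f_v$ for $v\neq v_1$ so that $f_{v_2}$ is special and $S^1$ is nonzero on them. Then \eqref{eq:fact}, applied with $v_2$, holds for arbitrary $f_{v_1}$. This gives $D=ZS_{\pi_{v_1}}$.

\emph{Step 3: positivity.} By Step 2, the form $\cP(\varphi)\overline{\cP(\varphi')}$ is $Z$ times the tensor product of the local sesquilinear forms. Fix $v$, and at every other place choose a member of the packet whose form is nonzero. We see that the forms on the members of $\Pkt(\Pi_v)$ become positive semidefinite, of rank at most one, after division by a common scalar $\epsilon_v$ of modulus one. At a non-split place we therefore obtain invariant linear forms $\ell_{\pi_v}$, not all zero, with
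\begin{equation}\label{eq:local}
I_v(f'_v)=\epsilon_v\sum_{\pi_v\in\Pkt(\Pi_v)}J_{\ell_{\pi_v},\ell_{\pi_v}}(f_v)\qquad\text{whenever $f_v$ matches $f'_v$.}
\end{equation}
This identity determines each $\ell_{\pi_v}$ up to a scalar of modulus one, which proves (iii).

At a split place, define $\ell_{\pi_v}$ by (i). For the canonical pairing $\ell$ we have $J_{\ell,\ell}(f_v)=\Theta_\tau(\Phi_{f_v})$, up to a constant coming from the measures, which is $1$ outside $\Sigma_0$. So, by Lemma \ref{lem:GL}(ii), the identity \eqref{eq:local} holds there up to a positive constant. This constant is independent of $\Pi$ and equals $1$ outside $\Sigma_0$.

Taking absolute values in the factorization of $|\cP(\varphi)|^2$ now gives \eqref{eq:main}, where $C$ is $|C_0|$ times finitely many such constants. Evaluating \eqref{eq:local} on the units gives (ii), by Theorem \ref{thm:transfer}(ii) and Lemma \ref{lem:GL}(i). By (ii), the formula does not change when $\Sigma$ is enlarged, so it holds for every admissible $\Sigma$. It extends by continuity to smooth vectors at infinity. \qed

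\subsection{Proof of Corollary \ref{cor:coh}}
The base change $\Pi$ is cuspidal because $N$ is odd. The representation $\Pi_0$ is tempered at its unramified places \cite{Clo}. It has an $l$-adic Galois representation $r$ with distinct Hodge--Tate weights \cite{CH}. Let $\mathcal G$ be the Zariski closure of the image of $r$, and let $F'/F$ be the finite extension cut out by $\mathcal G/\mathcal G^\circ$. By Sen's theorem \cite{Sen}, the Lie algebra of $\mathcal G^\circ$ contains, after extension of scalars, an element with distinct eigenvalues. So the set of $g\in\mathcal G^\circ$ for which $g^2$ has distinct eigenvalues is open and dense.

Suppose that $E\not\subset F'$. Since $\mathcal G^\circ$ is connected, the elements of $\mathrm{Gal}(\bar F/F')$ acting nontrivially on $E$ have Zariski dense image in $\mathcal G^\circ$. By Chebotarev's theorem, there are infinitely many inert places $v$ for which $r(\mathrm{Fr}_v)^2$ has distinct eigenvalues. Up to a common scalar, these are the Satake eigenvalues of $\Pi_v$. So (b) holds.

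At a real place, the packet is a packet of discrete series, and it contains a holomorphic one. The last assertion follows from parts (i) and (iii) of Theorem \ref{thm:main}. \qed

\appendix
\section{The results quoted from the literature}

\subsection{Endoscopy for symplectic groups}
The following statements are in \cite[Theorems 1.5.1, 1.5.2, 2.2.1, Corollary 2.1.2]{Art}, with the supplements indicated. All representations of $\GL_N$ have trivial central character.

\begin{enumerate}
\item[(A1)] Let $\Pi$ be self-dual and cuspidal on $\GL_N(\A_E)$. Each $\Pi_w$ determines a finite set $\Pkt(\Pi_w)$ of irreducible unitary representations of $\Sp_{2n}(E_w)$, stable under the contragredient. For irreducibility when $\Pi_w$ is not tempered, see \cite{Moe2,SpV}. We put $\Pkt(\Pi_v)=\prod_{w|v}\Pkt(\Pi_w)$. The part of the discrete spectrum with transfer $\Pi$ is the multiplicity-free sum of the members of $\Pkt(\Pi)$. It is cuspidal, by (A2) and strong multiplicity one.

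The set $\Pkt(\Pi_w)$ contains a spherical representation if and only if $\Pi_w$ is unramified, and then it contains exactly one. If $\Pi_w$ is square-integrable, the packet is a single square-integrable representation. If $\Pi_w$ is unramified and tempered with distinct Satake eigenvalues, the packet is a single irreducible principal series.

\item[(A2)] Every cuspidal representation of $\Sp_{2m}(\A_E)$ has an isobaric transfer to $\GL_{2m+1}(\A_E)$ with the corresponding infinitesimal character. Wherever the representation is spherical, so is the transfer, with the corresponding Satake parameter \cite[Lemma 4.1.1]{Tai}. At any finite place, the transfer is compatible with cuspidal supports \cite{Moe1}. In particular, representations of bounded level there have transfers in finitely many Bernstein components.

\item[(A3)] Let $v$ be a split place. Every $\Phi'\in C_c^\infty(S'(F_v))$ has the same stable orbital integrals as some $\Phi\in C_c^\infty(\Sp_{2n}(F_v))$, and conversely. For the converse at an archimedean place we take $\Phi$ finite under a maximal compact subgroup. (The transfer factor is trivial, and the quotient of the two Weyl discriminants is constant.) There is a constant $c>0$, depending only on $F_v$ and the measures, such that $\Phi$ and $\Phi'$ match if and only if
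\[\widetilde\Theta_{\Pi'}(\Phi')=c\sum_{\tau\in\Pkt(\Pi')}\Theta_\tau(\Phi)\]
for all tempered self-dual $\Pi'$. Here $\widetilde\Theta_{\Pi'}$ is the Whittaker-normalized twisted character. The identity then also holds for the local components $\Pi_w$ in (A1).

At infinity the equivalence holds for Schwartz functions. This follows from the transfer of Harish-Chandra Schwartz functions \cite{She2}, the character identities \cite{Mez}, and the density of stable tempered characters \cite{She1}.
\end{enumerate}

\subsection{Nonstandard endoscopy for Lie algebras}
Let $F$ be a $p$-adic field and $q$ a quadratic form of dimension $2k+1$. Regular semisimple elements $X\in\mathfrak{so}(q)$ and $Y\in\mathfrak{sp}_{2k}$ correspond if $\det(z-X)=z\det(z-Y)$. Their centralizers are then isomorphic, and we give them the same measure. A stable orbital integral is understood to be zero if there is no corresponding element.

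\begin{enumerate}
\item[(N1)] Every function in $C_c^\infty(\mathfrak{so}(q))$ has the same stable orbital integrals as some function in $C_c^\infty(\mathfrak{sp}_{2k})$. The converse holds if $q$ is split. See \cite{Wal1,Wal2,Ngo}.
\item[(N2)] Let $q$ be unimodular, and let $p$ be large in terms of $k$ and the ramification index of $F$. Give the hyperspecial subgroups volume one. Then the characteristic functions of $\mathfrak{so}(q)(\cO)$ and $\mathfrak{sp}_{2k}(\cO)$ have the same stable orbital integrals. This is the nonstandard fundamental lemma \cite{Ngo}, carried over to characteristic zero in \cite{Wal2}.
\end{enumerate}

\subsection{Periods on the general linear group}
\begin{enumerate}
\item[(P1)] Let $\Pi$ be the cuspidal base change of a self-dual $\Pi_0$, both with trivial central character. Let $\varphi\in\Pi$ have Whittaker function $\prod_vW_v$, with $W_v$ the normalized spherical function outside $\Sigma\supset\Sigma_0$. Then
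\begin{align*}
\|\varphi\|^2&=C_1\,\Res_{s=1}L^\Sigma(s,\Pi\times\Pi)\prod_{v\in\Sigma}\vartheta_v(W_v,W_v),\\
\int_{[H']}\varphi&=C_2\,\Res_{s=1}L^\Sigma(s,\Pi,\mathrm{As})\prod_{v\in\Sigma}\beta_v(W_v),\\
\int_{[U]}\varphi&=C_3\,L^\Sigma(1,\Pi_0\times\Pi_0\otimes\eta)\prod_{v\in\Sigma}\alpha_v(W_v).
\end{align*}
The constants $C_i$ are nonzero and independent of $\Pi$ and $\Sigma$, and the three $L$-values are finite and nonzero. The first two formulas are due to Jacquet--Shalika and Flicker; see \cite{Fli} and \cite[\S3]{Zha}. The third is \cite[Theorem 10.2]{FLO}, building on \cite{Jac}.

The inner product $\vartheta_v$ and the $H'(F_v)$-invariant form $\beta_v$ are integrals over mirabolic subgroups. For $\beta_v$, one first translates $W_v$ so that its character is trivial on $F_v$. The $U(F_v)$-invariant form $\alpha_v$ is the one attached to $\Pi_{0,v}$ in \cite{FLO}. All three are nonzero. We normalize them, by factors independent of $\Pi$, so that for $v\notin\Sigma_0$ their spherical values are the local $L$-factors. At a split place, $\alpha_v$ is the mirabolic pairing of the two factors after applying $g\mapsto{}^tg^{-1}$ to one of them, up to translations.

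\item[(P2)] Let $E/F$ be an unramified extension of $p$-adic fields. Let $\chi_0=(\chi_{0,1},\dots,\chi_{0,m})$ be a unitary unramified character of the diagonal torus of $\GL_m(F)$ such that $\chi=\chi_0\circ\Nm$ is regular. The principal series of $\chi_0$ determines a nonzero equivariant family $(\alpha_x)$ of invariant forms on the principal series of $\chi$, indexed by the Hermitian matrices $x$. The family does not depend on the ordering of the $\chi_{0,i}$. In the model induced from $\chi$, it is proportional to the open period attached to the character $x\mapsto\prod_i(\chi_{0,i}\eta^i)(x_{ii})$ of the diagonal Hermitian matrices. That is, in \eqref{eq:exp} its only coefficient above $\chi$ is at this character. Replacing $\chi_0$ by $\chi_0\eta$ multiplies $\alpha_x$ by $\eta(\det x)$, up to a constant. See \cite{Off} and \cite[\S12]{FLO}.
\end{enumerate}

\subsection{Multipliers}
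\begin{enumerate}
\item[(M)] Consider the Weyl-invariant holomorphic functions of the infinitesimal character of a real reductive group. Require moderate growth in the strips around the real subspaces attached to the identity and to the involutions of the root datum in the inner class of the group. Each such function $\mu$ defines an operator $\mu\star$ on the Schwartz algebra, with $\pi(\mu\star f)=\mu(\pi)\pi(f)$ for all irreducible admissible $\pi$.

Let $\Pi$ be cuspidal on $G'(\A)$, of level $K'$, with $K'$ hyperspecial outside $\Sigma$. There is a finite sum $\mu'$ of products of such functions with spherical Hecke operators at split places outside $\Sigma$ having two properties. First, $\mu'(\Pi)=1$. Second, for every Schwartz function $f'$ of level $K'$, the operator $\mu'\star f'$ maps $L^2([G'])$ into $\Pi$.

See \cite[\S\S2--3]{BLZZ}. As in \cite[\S4]{BLZZ}, the split places suffice because they determine an isobaric representation \cite[Theorem A]{Ram}.
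\end{enumerate}

\end{document}
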